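\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}
\newtheorem{nota}[thm]{Notation}
\newtheorem{claim}{Claim}
\numberwithin{equation}{thm}
\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\Ann{\operatorname{Ann}}
\def\Ker{\operatorname{Ker}}
\def\Pic{\operatorname{Pic}}
\def\FF{\mathbb{F}}
\def\NN{\mathbb{N}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\fa{\mathfrak{a}}
\def\fb{\mathfrak{b}}
\def\m{\mathfrak{m}}
\def\p{\mathfrak{p}}
\def\q{\mathfrak{q}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
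\def\cN{\mathcal{N}}
\def\cT{\mathcal{T}}

\begin{document}
\title{The rationality problem for $F$-thresholds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a commutative noetherian local ring of prime characteristic $p$. Huneke, Musta\c{t}\u{a}, Takagi and Watanabe asked whether the $F$-threshold $c^J(\fa)$ of a pair of ideals is always rational. We prove that it is rational if $R$ has dimension at most two and its residue field is algebraic over $\FF_p$. No grading is needed, and nothing is assumed about the ideals or the singularities of $R$. We also show that the answer is negative in every higher dimension and every prime characteristic: for each $d\ge3$ there is a $d$-dimensional isolated singularity over a finite field whose diagonal $F$-threshold $c^\m(\m)$ has degree $d-1$ over $\QQ$. The proof of rationality realizes $c^J(\fa)$ as an invariant of one element of an artinian module with a Frobenius action.
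\end{abstract}
\maketitle

\section{Introduction}

Let $R$ be a noetherian ring of prime characteristic $p$, and let $\fa,J$ be proper ideals with $\fa\subseteq\sqrt J$. For a power $q$ of $p$, denote by $\nu_\fa^J(q)$ the largest integer $n$ such that $\fa^n\not\subseteq J^{[q]}$. The \emph{$F$-threshold} of $\fa$ with respect to $J$ is
$$
c^J(\fa)=\lim_{q\to\infty}\frac{\nu_\fa^J(q)}{q}.
$$
Musta\c{t}\u{a}, Takagi and Watanabe \cite{MTW} defined these numbers for regular rings, where they serve as analogues of the jumping numbers of multiplier ideals. Huneke, Musta\c{t}\u{a}, Takagi and Watanabe \cite{HMTW} extended the definition to singular rings and connected it with tight closure, integral closure and multiplicities. They asked whether the limit always exists, and whether it is a rational number. Existence was proved by De Stefani, N\'u\~nez-Betancourt and P\'erez \cite{DNP}. This paper is about the second half of the question.

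Over an $F$-finite regular ring the $F$-thresholds of an ideal are the jumping numbers of its test ideals, and they are rational by work of Blickle, Musta\c{t}\u{a} and Smith \cite{BMS}, Katzman, Lyubeznik and Zhang \cite{KLZ}, and Schwede and Tucker \cite{ST}. Over singular rings the two sets of numbers differ, and rationality of $F$-thresholds has been obtained for special classes, such as Stanley-Reisner rings \cite{Ba}. In dimension two, Trivedi and Watanabe \cite{TW} and Trivedi \cite{Tr} used strong Harder-Narasimhan filtrations to prove that $c^J(\m)$ is rational when the ring is standard graded, $\m$ is its irrelevant ideal and $J$ is homogeneous and $\m$-primary. Our first main result treats arbitrary ideals of ungraded rings, under a condition on the residue field.

\begin{thm}\label{A}
Let $R$ be a noetherian local ring of characteristic $p$ with $\dim R\le2$. Suppose that the residue field of $R$ is algebraic over $\FF_p$. Then $c^J(\fa)$ is rational for all proper ideals $\fa,J$ with $\fa\subseteq\sqrt J$.
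\end{thm}

The ring need not be reduced, equidimensional or excellent. Note that $F$-thresholds, unlike multiplicities, cannot be read off from the normalization; see Remark \ref{planes}. A substantial part of the proof deals with the curves along which $R$ fails to be normal.

Several other invariants defined by the Frobenius map are known to take irrational values. This was shown for Hilbert-Kunz multiplicities by Brenner \cite{Br2} (see also \cite{Ab}), and for $F$-jumping numbers of rings that are not $\QQ$-Gorenstein by Ajit \cite{Aj}. Our second main result answers the question of \cite{HMTW} in the negative, already for the \emph{diagonal} $F$-threshold $c^\m(\m)$.

\begin{thm}\label{B}
Let $p$ be a prime and $d\ge3$ an integer. There exists a $d$-dimensional standard graded domain $R$ over a finite field of characteristic $p$, with irrelevant ideal $\m$ and normalization $\widetilde R$, that has the following properties.
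\begin{enumerate}[\rm(1)]
\item
$R$ is regular away from $\m$.
\item
$c^\m(\m)$ is an algebraic number of degree $d-1$. In particular, it is irrational.
\item
$c^{\m\widetilde R}(\m\widetilde R)=c^\m(\m)$.
\end{enumerate}
For $d=3$ one can arrange that $c^\m(\m)=(39-3\sqrt5)/16$.
\end{thm}

Together the two theorems locate the dimension in which rationality breaks down.

\begin{cor}
The following are equivalent for a prime $p$ and an integer $d\ge0$.
\begin{enumerate}[\rm(a)]
\item
All $F$-thresholds are rational in every $d$-dimensional noetherian local ring of characteristic $p$ whose residue field is algebraic over $\FF_p$.
\item
The diagonal $F$-threshold is rational for every $d$-dimensional noetherian local domain of characteristic $p$ with finite residue field.
\item
One has $d\le2$.
\end{enumerate}
\end{cor}

In dimension at most one the residue field plays no role (Proposition \ref{one}). We do not decide whether the condition on the residue field can be dropped in dimension two.

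The sections are arranged as follows. Section 2 expresses $F$-thresholds in terms of perfections and disposes of dimension one. Section 3 attaches a threshold to each element of an artinian module with a Frobenius action and proves that it is rational. Section 4 uses a uniform annihilator of $\Ext$ to make the syzygies of an ideal free over a finite extension. These results are combined in Section 5 to prove Theorem \ref{A}. Section 6, which can be read independently, contains the proof of Theorem \ref{B}.

\section{Preliminaries}

This section fixes our conventions and gives the description of $F$-thresholds that is used in the proof of Theorem \ref{A}.

\begin{conv}
(1) Rings are commutative of characteristic $p$, and $q$ denotes a power of $p$. Local rings denoted by $R$ are noetherian, with maximal ideal $\m$ and residue field $k$.\\
(2) The \emph{perfection} $R_\infty$ of a ring $R$ is the direct limit of $R\to R\to\cdots$ along the Frobenius map. If $R$ is local, then the maximal ideal $\m_\infty$ of $R_\infty$ is generated by the $q$-th roots, for all $q$, of generators of any $\m$-primary ideal. Hence $\m_\infty^2=\m_\infty$.\\
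(3) We fix generators $f_1,\dots,f_\mu$ of $\fa$, where $\mu\ge1$. An \emph{exponent} is a vector $s=(s_1,\dots,s_\mu)$ of nonnegative elements of $\ZZ[1/p]$. We put $|s|=\sum s_i$ and $f^s=\prod f_i^{s_i}\in R_\infty$, and compare exponents componentwise.
\end{conv}

\begin{dfn}
For an ideal $\fb$ of $R_\infty$ we set
$$
\gamma(\fb)=\sup\big(\{0\}\cup\{\,|s|\mid f^s\notin\fb\,\}\big).
$$
\end{dfn}

The first assertion below also recovers the existence of the limit proved in \cite{DNP}.

\begin{lem}\label{basic}
\begin{enumerate}[\rm(1)]
\item
One has $c^J(\fa)=\gamma(JR_\infty)$.
\item
The number $c^J(\fa)$ does not change on passing to $R_{\rm red}$ or to a faithfully flat noetherian $R$-algebra.
\item
One has $\gamma(\bigcap_i\fb_i)=\sup_i\gamma(\fb_i)$ for any family of ideals of $R_\infty$.
\item
If $R$ is local and $\m_\infty\fb'\subseteq\fb\subseteq\fb'$, then $\gamma(\fb)=\gamma(\fb')$.
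\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $\gamma=\gamma(JR_\infty)$, which is finite since $J$ contains a power of $\fa$. We have $f^s\in JR_\infty$ if and only if $f^{qs}\in J^{[q]}$ for some $q$ with $qs\in\NN^\mu$, and then this holds for all larger $q$. Hence $\liminf\nu_\fa^J(q)/q\ge\gamma$.

Fix a power $q_0$ of $p$. Only finitely many $s\in q_0^{-1}\NN^\mu$ satisfy $\gamma<|s|\le\gamma+1$, and for $q\gg0$ all of them satisfy $f^{qs}\in J^{[q]}$. If $b\in\NN^\mu$ and $|b|>q(\gamma+\mu/q_0)$, then rounding down shows that $b/q\ge s$ for one of these $s$. Thus $\limsup\nu_\fa^J(q)/q\le\gamma+\mu/q_0$. Now let $q_0\to\infty$.

(2) Reduction does not change the perfection, and a faithfully flat extension does not change $\nu_\fa^J(q)$.

(3) This is immediate from the definition.

(4) Clearly $\gamma(\fb')\le\gamma(\fb)$. Suppose that $f^s\notin\fb$. If $s'\le s$ and $s'\ne s$, then $f^{s-s'}\in\m_\infty$, so $f^{s'}\notin\fb'$. This gives $|s|\le\gamma(\fb')$.
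\end{proof}

Writing $\widehat R=k[[X_1,\dots,X_n]]/I$ and extending the coefficients to $\overline k$, we obtain a flat local extension of $R$ whose closed fiber is a field. By Lemma \ref{basic}(2), we may therefore always assume that a local ring is complete with algebraically closed residue field.

\begin{prop}\label{one}
All $F$-thresholds of a local ring $R$ with $\dim R\le1$ are rational.
\end{prop}

\begin{proof}
We may assume that $R$ is complete and reduced. If it is a field, then $c^J(\fa)=0$. Otherwise its normalization is a finite product $\prod V_i$ of discrete valuation rings, and the conductor contains a power of $\m$. Taking roots gives $\m_\infty\prod(V_i)_\infty\subseteq R_\infty$. Lemma \ref{basic} now shows $c^J(\fa)=\max_ic^{JV_i}(\fa V_i)$. If $v_i$ is the valuation of $V_i$, then the $i$-th term is $v_i(J)/v_i(\fa)$ when $\fa V_i\ne0$, and is $0$ otherwise.
\end{proof}

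\begin{rem}\label{planes}
This reduction to the normalization fails in dimension two. Let $R=k[[t,u,v]]/(uv)$, $J=(t+u,t+v)$ and $\fa=(t)$. Since $R$ is free over $k[[t+u,t+v]]$ with basis $1,t$ and $t^2=(\xi+\eta)t-\xi\eta$ for $\xi=t+u$, $\eta=t+v$, the coefficient of $t$ in $t^{2q-1}$ involves the monomial $(\xi\eta)^{q-1}$. Thus $t^{2q-1}\notin J^{[q]}$, while $t^{2q}\in J^{[q]}$, and $c^J(\fa)=2$. On each of the two components of $R$ the threshold is $1$.
\end{rem}

\section{Thresholds of elements of Frobenius modules}

Throughout this section $R$ is a complete local ring with perfect residue field, of any dimension, and $f_1,\dots,f_\mu\in\m$. We prove a rationality theorem for the following modules.

\begin{dfn}
A \emph{Frobenius module of artinian type} is an $R_\infty$-module $D$ with an additive bijection $F:D\to D$ such that:
\begin{enumerate}[(a)]
\item
$F(a\delta)=a^pF(\delta)$ for all $a\in R_\infty$ and $\delta\in D$;
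\item
there is an artinian $R$-submodule $H\subseteq D$ with $F(H)\subseteq H$ and $D=\bigcup_{e\ge0}F^{-e}(H)$.
\end{enumerate}
For $\delta\in D$ we put $c(\delta)=\gamma(\Ann_{R_\infty}\delta)$.
\end{dfn}

\begin{rem}\label{closed}
(1) The number $c(\delta)$ is finite, because a power of $\m$ kills $\delta$.\\
(2) These modules are closed under finite direct sums, and under quotients by $R_\infty$-submodules $Z$ with $F(Z)=Z$.
\end{rem}

We fix $D$ and $H$, and study the set $\cT=\{\,c(\delta)\mid\delta\in H\,\}$. The plan is that of \cite{KLZ}, where principal ideals of regular rings are treated: one excludes rational accumulation points by a stabilization theorem, and then uses multiplication by $p$.

\begin{lem}\label{T}
\begin{enumerate}[\rm(1)]
\item
One has $c(F\delta)=p\,c(\delta)$ for $\delta\in D$. In particular, $p\cT\subseteq\cT$.
\item
If $t\in\cT$ and $t>\mu$, then $t-1\in\cT$.
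\item
The set $\cT$ contains no infinite strictly decreasing sequence.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This follows from $F(f^s\delta)=f^{ps}F(\delta)$.

(2) Let $t=c(\delta)$ with $\delta\in H$. An exponent $s$ with $|s|>\mu$ has a component greater than $1$, so $t-1\le\max_ic(f_i\delta)$. The maximum is thus positive, and is attained at an index with $f_i\delta\ne0$. For such an index $c(f_i\delta)+1\le t$.

(3) Each set $H_t=\{\,\delta\in H\mid c(\delta)\le t\,\}$ with $t\ge0$ is an $R$-submodule of $H$, and $H_{t'}\subsetneq H_t$ if $t'<t\in\cT$. The assertion holds because $H$ is artinian.
\end{proof}

We need the theorem of Hartshorne and Speiser \cite{HS} for several operators at once. Its dual form is due to Blickle \cite[Proposition 2.13]{Bl}, who adapted an argument of Gabber. We recall the short proof.

\begin{lem}\label{hsl}
Let $q=p^e$ with $e\ge1$, and let $\Phi_b:H\to H$ be finitely many additive maps with $\Phi_b(a\delta)=a^q\Phi_b(\delta)$ for $a\in R$. Put $K_0=0$ and $K_{j+1}=\bigcap_b\Phi_b^{-1}(K_j)$. Then the chain $K_0\subseteq K_1\subseteq\cdots$ is eventually constant.
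\end{lem}

\begin{proof}
Since the Frobenius map of $R$ is finite, Matlis duality $(-)^\vee$ commutes with restriction of scalars along it. So the finitely generated module $M=H^\vee$ carries additive maps $\kappa_b$ with $\kappa_b(a^qm)=a\kappa_b(m)$. Write $\kappa(M')=\sum_b\kappa_b(M')$. The submodules $M_j=(H/K_j)^\vee$ satisfy $M_{j+1}=\kappa(M_j)$.

The operation $\kappa$ commutes with localization. Hence the supports of the modules $M_j/M_{j+1}$ form a descending chain of closed sets, which is constant for $j\ge j_0$, say. Suppose that this constant set is nonempty, and localize at one of its generic points $\p$. Then some power $\p^h$ kills $M_{j_0}/M_{j_0+1}$. For $u\in\p^h$ we have
$$
u^2M_{j_0}\subseteq u\kappa(M_{j_0})=\kappa(u^qM_{j_0})\subseteq\kappa(u^2M_{j_0}).
$$
By iteration $u^2M_{j_0}\subseteq M_j$ for all $j$. Thus $M_{j_0}/\bigcap_jM_j$ has finite length over $R_\p$, and the localized chain stabilizes. This is a contradiction.
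\end{proof}

\begin{lem}\label{gap}
Let $\alpha\ge\mu+1$, and suppose that $(q-1)\alpha\in\ZZ$ for some $q=p^e>1$. Then $\cT\cap(\alpha-\varepsilon,\alpha)=\emptyset$ for some $\varepsilon>0$.
\end{lem}

\begin{proof}
Put $r=(q-1)\alpha$. Apply Lemma \ref{hsl} to the maps $\Phi_b=f^bF^e$, where $b\in\NN^\mu$ and $|b|=r$, and choose $j\ge1$ such that $K_j=K_{j+1}=\cdots$. We have
$$
\Phi_{b_i}\cdots\Phi_{b_1}(\delta)=F^{ei}(f^{b_1/q+\cdots+b_i/q^i}\delta),\qquad
|b_1/q+\cdots+b_i/q^i|=\alpha(1-q^{-i}).
$$
Let $\delta\in H$ satisfy $c(\delta)<\alpha$. These formulas show that $\delta\in K_i$ for $i\gg0$, and hence $\delta\in K_j$.

Take an exponent $s$ with $|s|\ge\alpha-q^{-j}$. Starting from $s^{(0)}=s$, we construct exponents $s^{(i)}$ with $|s^{(i)}|\ge\alpha-q^{i-j}$ for $1\le i\le j$. Given $s^{(i-1)}$, we have
$$
|qs^{(i-1)}|\ge r+\alpha-q^{i-j}\ge r+\mu.
$$
So there exists $b_i\in\NN^\mu$ with $|b_i|=r$ and $b_i\le qs^{(i-1)}$, and we put $s^{(i)}=qs^{(i-1)}-b_i$. It follows that $s\ge b_1/q+\cdots+b_j/q^j$. As $\delta\in K_j$ and $F$ is injective, $f^s\delta=0$. Therefore $c(\delta)\le\alpha-q^{-j}$, and we can take $\varepsilon=q^{-j}$.
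\end{proof}

\begin{thm}\label{frob}
For every element $\delta$ of a Frobenius module of artinian type, the number $c(\delta)$ is rational.
\end{thm}

\begin{proof}
By Lemma \ref{T}(1), it is enough to show $\cT\subseteq\QQ$. Suppose that $t\in\cT$ is irrational. Let $t_j\in(\mu+1,\mu+2]$ be congruent to $p^jt$ modulo $\ZZ$. The numbers $t_j$ are distinct, and they belong to $\cT$ for $j\gg0$ by Lemma \ref{T}(1) and (2).

Let $\Omega$ be the set of accumulation points of the sequence $(p^jt)$ in $\RR/\ZZ$. It is nonempty and compact, and $p\Omega\subseteq\Omega$. By Lemma \ref{T}(3), every real number is the left end of an open interval disjoint from $\cT$. Hence the closure of $\cT$ is countable, and so is $\Omega$. Choose a minimal nonempty closed subset $\Omega_0\subseteq\Omega$ with $p\Omega_0\subseteq\Omega_0$. Being countable and compact, it has an isolated point $z$. Minimality implies that $\{\,p^ez\mid e\ge1\,\}$ is dense in $\Omega_0$, so $qz=z$ for some $q>1$.

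Let $\alpha\in(\mu+1,\mu+2]$ represent $z$. The $t_j$ accumulate at no point from above, so they accumulate at $\alpha$ from below. This contradicts Lemma \ref{gap}.
\end{proof}

\section{Syzygies over finite extensions of normal surface singularities}

This section is the only place where the condition on the residue field is used. The idea is to apply the pigeonhole principle to Frobenius pullbacks, as was done by Brenner \cite{Br1} for bundles on projective curves and by Monsky and Teixeira \cite{MT} for ideals in two variables. In our setting the necessary finiteness comes from the following consequence of the annihilation of $\Ext$ over an isolated singularity. Its proof follows that of \cite[Proposition 6.1(2)]{DT}.

\begin{lem}\label{finite}
Let $S$ be a two-dimensional complete normal local domain with finite residue field. For each $r$, there are only finitely many isomorphism classes of maximal Cohen-Macaulay $S$-modules of rank $r$.
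\end{lem}

\begin{proof}
The ring $S$ is a complete equicharacteristic Cohen-Macaulay isolated singularity with perfect residue field. By \cite[Theorem 1.1(1)]{DT}, some parameter ideal $Q$ kills $\Ext_S^i(M,N)$ for all $i>0$ and all maximal Cohen-Macaulay modules $M,N$. By \cite[Proposition 2.2]{Ta}, it follows that each such $M$ is a direct summand of the second syzygy of $M/QM$ over $S$. If $M$ has rank $r$, then $M/QM$ has length $r\cdot\ell(S/Q)$. The finite ring $S/Q$ has only finitely many modules of this length, and the Krull-Schmidt theorem finishes the proof.
\end{proof}

We also use two classical theorems. First, a complete normal surface singularity over an algebraically closed field $k$ is the completion of a $k$-algebra of finite type at a maximal ideal. This is a case of the algebraization of isolated singularities \cite[Theorem 3.8]{Ar}; see also \cite{El}. Second, let $\cE$ be a vector bundle on an $\FF_p$-scheme with absolute Frobenius $F$. If $(F^e)^*\cE\cong\cE$ for some $e\ge1$, then $\cE$ becomes trivial on a finite \'etale cover \cite[Satz 1.4]{LS}.

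\begin{prop}\label{cover}
Let $S$ be a two-dimensional complete normal local domain with residue field $\overline{\FF}_p$. Let $g=(g_1,\dots,g_n)$ generate an ideal $J$ primary to the maximal ideal. Then there is a module-finite extension $S\subseteq T$ of normal local domains such that $\Ker(g:T^n\to T)$ is free.
\end{prop}

\begin{proof}
By Schanuel's lemma, the conclusion does not depend on the choice of generators. Write $S$ as the completion of an algebra of finite type over $\overline{\FF}_p$. As $J$ has finite colength, we may take the $g_i$ in this algebra. The algebra, its maximal ideal and the $g_i$ are defined over a finite field. Completing a model, we get a flat local map $S_0\to S$ whose closed fiber is a field, where $S_0$ is complete with finite residue field and contains the $g_i$. The ring $S_0$ is normal of dimension two.

On the punctured spectrum $U_0$ of $S_0$ the map $g$ is surjective, so its kernel $\cE_0$ is a vector bundle. The modules $\Gamma(U_0,(F^e)^*\cE_0)$ are reflexive of rank $n-1$, hence maximal Cohen-Macaulay. By Lemma \ref{finite}, two of them are isomorphic. Let $\cE$ be the pullback of $\cE_0$ to the punctured spectrum $U$ of $S$. Then $(F^a)^*\cE\cong(F^b)^*\cE$ for some $a<b$.

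Choose a connected finite \'etale cover $U'\to U$ that trivializes $(F^a)^*\cE$, and let $\pi:U'\to U$ be its composite with $F^a$. Then $U'$ is normal, $\pi$ is finite and surjective, and $\pi^*\cE$ is trivial. Let $T$ be the integral closure of $S$ in the function field of $U'$, embedded by $\pi$. It is a module-finite normal local domain with punctured spectrum $U'$. Thus $\Ker(g:T^n\to T)=\Gamma(U',\pi^*\cE)$ is free.
\end{proof}

\section{$F$-thresholds of two-dimensional local rings}

In this section we prove Theorem \ref{A}. We first reduce to the case where $J$ is $\m$-primary, and then construct a Frobenius module to which Theorem \ref{frob} applies.

\begin{nota}\label{setup}
(1) Let $R$ be a reduced complete local ring of dimension two with coefficient field $k=\overline{\FF}_p$. Let $g=(g_1,\dots,g_n)$ be a row of generators of $J$.\\
(2) Let $S$ be the product of the normalizations of the rings $R/\q$, where $\q$ runs over the primes with $\dim R/\q=2$. We have $R_\q=S_\q$ for these primes, so none of them contains the image of the evaluation map $\Hom_R(S,R)\to R$ at $1$. By prime avoidance, we can fix an $R$-linear map $\iota:S\to R$ such that
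$$
x=\iota(1)
$$
belongs to $\m$ and to none of these primes. Then $\dim R/xR=1$. Let $y$ be any element such that $(x,y)$ is $\m$-primary.\\
(3) For an $R$-algebra $C$ we put
$$
I_C=\bigcup_qx^{1/q}C_\infty,\qquad\overline C=C_\infty/I_C=(C/xC)_\infty.
$$
\end{nota}

Away from the locus $x=0$, membership in $J$ can be tested in a finite extension, in the following sense. The lemma holds for any ring $R$ and any $x\in R$.

\begin{lem}\label{descent}
Let $T$ be an $R$-algebra on which $x$ is a nonzerodivisor, and let $\psi:T\to R$ be an $R$-linear map with $\psi(1)=xu$, where $u\in R$. Let $z\in I_R$, and suppose that its image in $T_\infty$ lies in $JI_T$. Then $u^{1/q}z\in JR_\infty$ for all $q$.
\end{lem}

\begin{proof}
For $q\gg0$ the element $z^q$ is the image of $xz_1$ for some $z_1\in R$, and we can arrange an equality $xz_1=x\sum_ig_i^qt_i$ in $T$ with $t_i\in T$. Cancelling $x$ and applying $\psi$, we get $uxz_1=\sum_ig_i^q\psi(t_i)$. Taking $q$-th roots proves the assertion for $q\gg0$, and hence for all $q$.
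\end{proof}

\begin{lem}\label{torsion}
The $y$-power torsion submodule of $R_\infty/JR_\infty$ is killed by a single power of $y$.
\end{lem}

\begin{proof}
We begin by proving the same statement for $S_\infty/JS_\infty$. For this we may treat one factor of $S$ at a time, and assume $JS\ne0$. The ring $S_y$ is a Dedekind domain, so there are elements $a_i$ of the fraction field with $a_iJ\subseteq S$ and $\sum a_ig_i=y^h$ for some $h$. Enlarging $h$, we may assume that the $a_i$ have no poles at the height one primes containing $y$. Let $z\in S_\infty$ satisfy $y^jz\in JS_\infty$. For $q\gg0$ the element $(a_iz)^q$ lies in $S_y$ and has no poles at those primes, so it lies in $S$. Hence $y^hz=\sum g_i(a_iz)\in JS_\infty$.

Now set
$$
Z=\{\,(b,z)\in S_\infty^n\times R_\infty\mid gb=z\text{ in }S_\infty\,\},
$$
and let $Y$ be the image of the second projection $Z\to R_\infty/JR_\infty$. By the first paragraph, a fixed power of $y$ sends all $y$-power torsion of $R_\infty/JR_\infty$ into $Y$. It remains to bound the torsion of $Y$.

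Lemma \ref{descent} with $\psi=\iota$ shows that $Z\cap(I_S^{\oplus n}\times I_R)$ maps to zero in $Y$. So $Y$ is a subquotient of $\overline S^n\times\overline R$ as a module over the valuation ring $O=k[[y]]_\infty$. The rings $\overline R$ and $\overline S$ are integral and torsion-free over $O$. After inverting $y$, they become reduced finite algebras over the perfect field $O_y$. The trace form therefore embeds them in free $O$-modules of finite rank. Thus $Y\cong X/X'$ with $X'\subseteq X\subseteq O^l$.

Put $X''=X'_y\cap O^l$. The module $O^l/X''$ is finitely generated and torsion-free, hence free, so $X''$ is finitely generated. Consequently a power of $y$ kills $X''/X'$, which contains the torsion of $Y$.
\end{proof}

\begin{prop}\label{primary}
There exist an $\m$-primary ideal $J'\supseteq J$ and a rational number $c'$ such that $c^J(\fa)=\max\{c^{J'}(\fa),c'\}$.
\end{prop}

\begin{proof}
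Let $y^h$ kill the torsion in Lemma \ref{torsion}, with $h\ge1$. Then
$$
JR_\infty=(JR_\infty:y^\infty)\cap(J+(y^h))R_\infty.
$$
By Lemma \ref{basic}, the number $\gamma(JR_\infty:y^\infty)$ is the supremum of $0$ and the numbers $c^{JR_\p}(\fa R_\p)$, where $\p$ runs over the primes with $J\subseteq\p$ and $y\notin\p$. These numbers are rational by Proposition \ref{one}. If one of them is nonzero, then $\fa R_\p$ is not nilpotent, so $\p$ contains a minimal prime $\q$ of $R$ with $J\not\subseteq\q$. Since $\p\ne\m$, it is then a minimal prime of $J+\q$. There are only finitely many such primes, and hence the supremum is rational.

We have shown that $c^J(\fa)$ is the maximum of $c^{J+(y^h)}(\fa)$ and a rational number. Repeat the argument with $J+(y^h)$ and $x+y$ in place of $J$ and $y$.
\end{proof}

The next proposition is the main step. We keep track of the curve $x=0$ by enlarging the top local cohomology module of a finite cover, and then glue copies of the enlarged module along the branches of that curve.

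\begin{prop}\label{realize}
Suppose that $J$ is $\m$-primary. Then there exist a finite free local extension $R\to R'$ and an element $\eta$ of a Frobenius module of artinian type over $R'$ such that $c^J(\fa)=c(\eta)$.
\end{prop}

\begin{proof}
Apply Proposition \ref{cover} to each factor of $S$, and let $T$ be the product of the resulting rings. It has the following properties.
\begin{enumerate}[(a)]
\item
The elements $x,y$ are nonzerodivisors on $T$, and $T_x\cap T_y=T$ in $T_{xy}$.
\item
There is a complex $0\to T^{n-1}\xrightarrow{\varphi}T^n\xrightarrow{g}T\to0$ that becomes split exact on inverting either $x$ or $y$.
\item
There is an integer $l\ge1$ such that for each $u\in\{x^l,y^l\}$ some $R$-linear map $T\to R$ sends $1$ to $xu$.
\end{enumerate}
To see (c), note that $S\to T$ splits at each nonmaximal prime of $S$, where $S$ is a field or a discrete valuation ring. So there are $S$-linear maps $T\to S$ sending $1$ to $x^l$ and to $y^l$, and we compose them with $\iota$.

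Next we split the branches of $x=0$. The rings $R/xR$ and $T/xT$ are finite over $k[[y]]$. Choose a finite normal extension $K$ of $k((y))$ into which the residue fields at all their minimal primes embed. Let $V$ be the integral closure of $k[[y]]$ in $K$. The ring $R'=R\otimes_{k[[y]]}V$ is complete local and finite free over $R$, so passing to it does not change $c^J(\fa)$. From now on we write $R,T$ for $R'$ and $T\otimes_{k[[y]]}V$. These rings may be nonreduced, but (a), (b) and (c) persist, and $V\subseteq R$.

By the choice of $K$, the rings $(R/xR)_{\rm red}$ and $(T/xT)_{\rm red}$ are $V$-subalgebras of finite colength in products $V^\sigma$ and $V^\tau$. Passing to perfections, we obtain
\begin{equation}\label{branches}
\m_\infty V_\infty^\sigma\subseteq\overline R\subseteq V_\infty^\sigma,\qquad
\m_\infty V_\infty^\tau\subseteq\overline T\subseteq V_\infty^\tau.
\end{equation}
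In particular, $\overline R_y=K_\infty^\sigma$ and $\overline T_y=K_\infty^\tau$. Put $A=R_\infty$ and $B=T_\infty$. We call the $\sigma$ coordinate maps $\chi:A\to V_\infty$ the \emph{branches}. They are all the $V_\infty$-algebra maps $A\to V_\infty$ that kill $x$. Note that (a) and (b) hold with $B$ in place of $T$.

Let $B'$ be the inverse image of $V_\infty^\tau$ under the surjection $B_y\to K_\infty^\tau$, and define
$$
D_1=B_{xy}/(B_x+B'),\qquad D_2=K_\infty^\sigma/V_\infty^\sigma,\qquad D=D_1^{n-1}\oplus D_2.
$$
The $p$-th power map acts bijectively on these $A$-modules, and makes them Frobenius modules of artinian type. Indeed, for $D_2$ we take $H=(K/V)^\sigma$. For $D_1$ we take the image of $T_{xy}$, which is a quotient of
$$
T_{xy}/(T_x+xT_y)\cong T_{xy}/(T_x+T_y)=H^2_\m(T).
$$
Since $B_x\cap B_y=B\subseteq B'$, the image $N_1$ of $B_y$ in $D_1$ is $B_y/B'=(K_\infty/V_\infty)^\tau$. Put
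$$
N=N_1^{n-1}\oplus D_2\subseteq D.
$$
This is a finite direct sum of copies of $K_\infty/V_\infty$. On each copy $F$ is the $p$-th power map and $A$ acts through a branch. Grouping the copies, we write $N=\bigoplus_\chi N_\chi$.

Choose $h\ge1$ and $\alpha,\beta\in R^n$ with $g\alpha=x^h$ and $g\beta=y^h$. By (b), there is an element $\delta\in T_{xy}^{n-1}$ such that $\varphi(\delta)=\alpha/x^h-\beta/y^h$. Define an $A$-linear map
$$
\theta:A\to D,\qquad z\mapsto(z\delta,\ z/y^h).
$$

\begin{claim}\label{c1}
One has $\theta(JA)\subseteq N$ and $\m_\infty\Ker\theta\subseteq JA$.
\end{claim}

Let $e_1,\dots,e_n$ be the standard basis of $T^n$. We have
$$
\varphi(g_i\delta)=(g_i\alpha/x^h-e_i)-(g_i\beta/y^h-e_i).
$$
Both terms are killed by $g$, so (b) gives $g_i\delta\in T_x^{n-1}+T_y^{n-1}$. Thus $\theta(g_i)\in N$.

For the second inclusion, let $z=\varepsilon z_0$ with $\varepsilon\in\m_\infty$ and $\theta(z_0)=0$. By \eqref{branches}, we have $\varepsilon B'\subseteq B+I_TB_y$ and $\varepsilon V_\infty^\sigma\subseteq\overline R$. Hence we can write
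$$
z\delta=v-w,\qquad z\equiv y^hz'\pmod{I_R},
$$
where $z'\in A$, the entries of $v$ lie in $B_x$, and those of $w$ lie in $I_TB_y$. The vector
$$
b=z\alpha/x^h-\varphi(v)=z\beta/y^h-\varphi(w)
$$
has entries in $B_x\cap B_y=B$, and $gb=z$ in $B$. The entries of $b-z'\beta$ lie in $B\cap I_TB_y$, which equals $I_T$ because $y$ is a nonzerodivisor on $\overline T$. So the element $z-y^hz'$ of $I_R$ maps to $g(b-z'\beta)\in JI_T$. Lemma \ref{descent} and (c) give $\m_\infty(z-y^hz')\subseteq JA$, and therefore $\m_\infty z\subseteq JA$. As $\m_\infty^2=\m_\infty$, the claim follows.

For each branch $\chi$, let $\Sigma_\chi\subseteq N_\chi$ be the $V_\infty$-submodule generated by the components $\theta(g_1)_\chi,\dots,\theta(g_n)_\chi$. Then $\Sigma=\bigoplus_\chi\Sigma_\chi$ is an $A$-submodule of $N$. Put $\fb=\theta^{-1}(\Sigma)$.

\begin{claim}\label{c2}
One has $\m_\infty\fb\subseteq JA\subseteq\fb$.
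\end{claim}

The second inclusion is clear. By \eqref{branches}, every element of $\m_\infty V_\infty^\sigma$ comes from $A$, so $\m_\infty\Sigma\subseteq\theta(JA)$. Hence $\m_\infty\fb\subseteq JA+\Ker\theta$. Multiplying by $\m_\infty$ and using Claim \ref{c1}, we get the first inclusion.

The submodule $\Sigma$ need not be stable under $F$, so $D/\Sigma$ need not be a Frobenius module. The last claim gets around this.

\begin{claim}\label{c3}
The $A$-module $D/\Sigma$ embeds in a Frobenius module of artinian type.
\end{claim}

Fix a branch $\chi$, write $N_\chi=(K_\infty/V_\infty)^m$, and let $\pi_1,\dots,\pi_m:N\to K_\infty/V_\infty$ be the projections onto these $m$ copies. The map
$$
N^m\to K_\infty/V_\infty,\qquad(\xi_1,\dots,\xi_m)\mapsto\textstyle\sum_i\pi_i(\xi_i)
$$
commutes with $F$, and it is $A$-linear if $A$ acts on the target through $\chi$. Let $Z_\chi$ be its kernel. By Remark \ref{closed}, both $D/N$ and $D_\chi=D^m/Z_\chi$ are Frobenius modules of artinian type.

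The inverse image $\Lambda$ of $\Sigma_\chi$ in $K_\infty^m$ is a finitely generated module over the valuation ring $V_\infty$, and it contains $V_\infty^m$. So it is free of rank $m$. Let $\lambda_1,\dots,\lambda_m$ be the coordinate functions on $K_\infty^m$ with respect to a basis of $\Lambda$. They are rows $\lambda_j=(\lambda_{j1},\dots,\lambda_{jm})$ with entries in $V_\infty$, since $V_\infty^m\subseteq\Lambda$. As $V_\infty\subseteq A$, we have $A$-linear maps
$$
\rho_{\chi,j}:D\to D_\chi,\qquad\xi\mapsto(\lambda_{j1}\xi,\dots,\lambda_{jm}\xi).
$$
An element $\xi\in N$ is killed by $\rho_{\chi,j}$ exactly when $\sum_i\lambda_{ji}\pi_i(\xi)=0$ in $K_\infty/V_\infty$. This holds for all $j$ if and only if $\xi_\chi\in\Sigma_\chi$. Hence the projection $D\to D/N$ and the maps $\rho_{\chi,j}$, for all $\chi$ and $j$, have common kernel $\Sigma$. This proves the claim.

Let $\eta$ be the image of $\theta(1)$ under the embedding of Claim \ref{c3}. Its annihilator is $\fb$. Claim \ref{c2} and Lemma \ref{basic} yield $c(\eta)=\gamma(\fb)=\gamma(JA)=c^J(\fa)$.
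\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Proposition \ref{one} we may assume $\dim R=2$, and by Lemma \ref{basic}(2) we may assume that $R$ is as in Notation \ref{setup}. Proposition \ref{primary} allows us to assume that $J$ is $\m$-primary. Now apply Proposition \ref{realize} and Theorem \ref{frob}.
\end{proof}

\section{$F$-thresholds of rings of higher dimension}

In this section we construct the rings of Theorem \ref{B}. The irrationality comes from the boundary of an ample cone. This device goes back to Cutkosky \cite{Cu}, and it was brought into Hilbert-Kunz theory by Brenner \cite{Br2}; cones over abelian surfaces are used for that purpose in \cite{Ab}. We choose a projective embedding for which the top degree of $R/\m^{[q]}$ can be computed exactly.

Let $k=\overline{\FF}_p$, let $d\ge3$, and put $r=d-1$. Take an elliptic curve $E$ over $k$ and set $X=E^r$. The product polarization gives a homomorphism $P\mapsto\cL_P$ from the group of symmetric integer $r\times r$ matrices to $\Pic X$. We use the following standard facts; see \cite[\S\S16, 17, 21]{Mu}.
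\begin{itemize}
\item
If $P$ is positive definite, then $\cL_P$ is ample, $\cL_{3P}$ is very ample, $H^0(X,\cL_P)\ne0$, and $H^i(X,\cL_P)=0$ for $i>0$.
\item
If $H^0(X,\cL_P)\ne0$, then $\cL_P$ is nef and $P$ is positive semidefinite.
\end{itemize}

\begin{nota}
Fix a positive definite symmetric integer matrix $P$ whose largest eigenvalue $\rho$ is irrational, and an integer $l>d\rho$. With $I$ the identity matrix, put
$$
\cM=\cL_{3(lI-P)},\qquad\cN=\cL_{3P},\qquad\cL=\cM\otimes\cN=\cL_{3lI}.
$$
These bundles are very ample. Choose a base point free subspace $W\subseteq H^0(X,\cM)$ of dimension $r+1$. Let $R$ be the subalgebra of $\widetilde R=\bigoplus_{n\ge0}H^0(X,\cL^n)$ generated by the subspace $W\cdot H^0(X,\cN)$ of $H^0(X,\cL)$, and let $\m$ be its irrelevant ideal.
\end{nota}

The linear system $R_1$ defines the composite of a closed embedding of $X$ into a product of two projective spaces with a Segre embedding. Hence $R$ is a standard graded domain of dimension $d$ that is regular away from $\m$. Its normalization is $\widetilde R$, and $R_n=\widetilde R_n$ for $n\gg0$.

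\begin{prop}\label{nu}
For $q\gg0$ one has
$$
\nu_\m^\m(q)=\nu_{\m\widetilde R}^{\m\widetilde R}(q)=\lfloor dq(1-\rho/l)\rfloor.
$$
\end{prop}

\begin{proof}
Let $q\gg0$ and $n\ge(r-1)q$, so that $n\ge q$. Put $\cG=\cL^n\otimes\cN^q$. For a space of sections, we use the superscript $[q]$ to denote the span of their $q$-th powers. In degree $q+n$, both $R/\m^{[q]}$ and $\widetilde R/\m^{[q]}\widetilde R$ are the cokernel of the composite of the multiplication maps
\begin{equation}\label{mult}
W^{[q]}\otimes H^0(\cN)^{[q]}\otimes H^0(\cL^n)\to W^{[q]}\otimes H^0(\cG)\to H^0(\cL^{q+n}).
\end{equation}

We first show that the left map is surjective. Choose $r+1$ sections of $\cN$ with no common zero. The Koszul complex on their $q$-th powers resolves $\cG$, and its terms in homological degrees $i=0,\dots,r$ are direct sums of copies of $\cL^n\otimes\cN^{-iq}$. These bundles are ample, as $nl\ge ql>rq\rho$. So they have no higher cohomology, and $H^0(\cL^n)^{r+1}\to H^0(\cG)$ is surjective.

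For the right map, consider the exact Koszul complex
$$
0\to\cK_{r+1}\to\cdots\to\cK_1\to\cK_0\to0,\qquad
\cK_i=\textstyle\bigwedge^iW^{[q]}\otimes\cG\otimes\cM^{(1-i)q}.
$$
We have $\cG\otimes\cM^{(1-i)q}=\cL^{n-(i-1)q}\otimes\cN^{iq}$, which is ample for $1\le i\le r$. Breaking the complex into short exact sequences, we find that the cokernel of \eqref{mult} is $H^r(X,\cK_{r+1})$. Since the canonical bundle of $X$ is trivial, this space is dual to
$$
H^0\big(X,\cL_{3((rq-n)lI-dqP)}\big).
$$
It is nonzero if $(rq-n)l>dq\rho$ and zero if $(rq-n)l<dq\rho$. Equality cannot occur, because $\rho$ is irrational.

Thus, for $j\ge rq$, the two quotient rings are nonzero in degree $j$ exactly when $j<dq(1-\rho/l)$. This bound exceeds $rq$, as $l>d\rho$. So both rings have top degree $\lfloor dq(1-\rho/l)\rfloor$. Finally, $\m^j=R_{\ge j}$ for all $j$ and $\m^j\widetilde R=\widetilde R_{\ge j}$ for $j\gg0$, which gives the assertion.
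\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The determinant of a generic symmetric matrix is irreducible, and hence so is its characteristic polynomial. By Hilbert's irreducibility theorem, some symmetric integer $r\times r$ matrix $P$ has a characteristic polynomial that is irreducible over $\QQ$. Adding a multiple of $I$, we make $P$ positive definite. Its largest eigenvalue $\rho$ has degree $r=d-1\ge2$. Proposition \ref{nu} gives
$$
c^\m(\m)=c^{\m\widetilde R}(\m\widetilde R)=d(1-\rho/l),
$$
which also has degree $d-1$. The variety $X$ and its embedding are defined over a finite subfield of $k$. Descending to that field preserves the thresholds, by faithful flatness, and the other stated properties.

For $d=3$, take $P=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $l=8$. Then $\rho=(3+\sqrt5)/2<8/3$, and the threshold is $(39-3\sqrt5)/16$.
\end{proof}

\end{document}
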